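\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{claim}{Claim}

\newcommand{\tww}{\mathrm{tww}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\Pp}{\mathcal{P}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\Ee}{\mathcal{E}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sco}{\mathsf{c}}
\newcommand{\sla}{\mathsf{l}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{The Exponential Cost of Approximating Twin-Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Twin-width determines on which hereditary classes of ordered graphs
first-order model-checking is tractable. We study how well a contraction
sequence, the decomposition behind this parameter, can be approximated.
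We show that for every sufficiently large fixed $d$ it is NP-hard to
distinguish graphs of twin-width at most $d$ from graphs of twin-width at
least $2^{d-14\sqrt d}$. Hence, unless $\mathrm{P}=\mathrm{NP}$, twin-width
has no constant-factor, polynomial or subexponential approximation, even in
time $n^{f(d)}$. The lower bound also holds for ordered graphs, and there we
match it: a polynomial-time algorithm finds a contraction sequence of width
$2^{d+\Oh(\log d)}$ in every ordered graph of twin-width $d$. The best
possible guarantee for ordered graphs is therefore $2^{(1+o(1))d}$.
\end{abstract}

\section{Introduction}

Most algorithmic meta-theorems come with two algorithms. The first computes a
decomposition of the input structure, and the second evaluates a formula
along this decomposition. The running time of the second depends on the width
that the first achieves. For treewidth and rank-width nothing is lost at this
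point, as optimal decompositions can be found in fixed-parameter
time~\cite{Bod,HO}.

Eickmeyer et al.~\cite{MCOS} investigated what happens to model-checking when
formulas have access to a linear order. They showed that a given order makes
first-order model-checking $\mathrm{AW}[*]$-hard already on matchings. For
order-invariant and successor-invariant formulas they obtained tractability
by constructing an order, or a successor relation, that keeps a suitable
width parameter bounded. For instance, from a graph of clique-width $k$ they
compute an ordered copy together with a decomposition of width $2^{k+2}$.

For first-order logic with an order, the suitable parameter turned out to be
\emph{twin-width}. It was introduced by Bonnet, Kim, Thomass\'e and
Watrigant~\cite{tww1}, following work of Guillemot and Marx on
permutations~\cite{GM}, and its decompositions are called \emph{contraction
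sequences}. Given a contraction sequence of bounded width, every first-order
sentence can be evaluated in linear time~\cite{tww1}. This includes
order-invariant sentences, because a contraction sequence provides an order
that does not increase its width. Conversely, Bonnet et al.~\cite{tww4}
proved that model-checking is $\mathrm{AW}[*]$-hard on every hereditary class
of ordered graphs of unbounded twin-width.

Computing contraction sequences has remained the main algorithmic problem of
this theory. Dreier, M\"ahlmann and Toru\'nczyk~\cite{DMT} recently proved
that plain first-order model-checking is fixed-parameter tractable on all
monadically dependent classes, so no contraction sequence is needed for that
purpose. The approach to order-invariant formulas just described does need
one. So do the efficient algorithms for concrete problems, such as finding an
independent set of size $k$ in time $\Oh(k^2d^{2k}n)$ from a sequence of
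width~$d$~\cite{tww3}.

The known bounds are far apart. Berg\'e, Bonnet and D\'epr\'es~\cite{BBD}
showed that recognising graphs of twin-width at most $4$ is NP-complete. This
excludes approximation ratios below $5/4$, but to our knowledge not even a
polynomial-time $2$-approximation has been ruled out. On the algorithmic
side, for \emph{ordered} graphs of twin-width $d$ a sequence of width
$2^{\Oh(d^4)}$ can be computed in fixed-parameter time~\cite{tww4}.

Our main result, Theorem~\ref{thm:hard}, is that an exponential loss is
unavoidable. For every fixed $d\ge 1296$ it is NP-hard to distinguish
\[
  \text{twin-width at most } d \qquad\text{from}\qquad
  \text{twin-width at least } 2^{d-14\sqrt d}.
\]
This holds both for graphs and for ordered graphs. As $d$ is fixed, it
applies to fixed-parameter algorithms and even to algorithms running in time
$n^{f(d)}$.

We complement this with a polynomial-time algorithm that computes, for an
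ordered graph of twin-width $d$, a contraction sequence of width
$2^{d+\Oh(\log d)}$ (Theorem~\ref{thm:alg}). This determines the
approximability of twin-width on ordered graphs, including the leading
constant in the exponent. For graphs without an order we obtain only the
lower bound. We do not decide whether some larger function of $d$ can be
achieved there.

The hardness proof is an elementary reduction from $3$-colourability. We view
a contraction sequence as a schedule. Certain sets of $2^t$ vertices can be
contracted at cost about $t$ once other sets have been contracted, and only
at cost about $2^t$ before that. This enforces precedence constraints that
survive an exponential relaxation of the width. The constraints force many
\emph{jobs} to be running at one moment, and running jobs are charged to
shared vertices. A proper $3$-colouring yields a schedule in which at most
two running jobs share a vertex. Without one, every schedule has a moment at
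which exponentially many do.

Several ingredients have precursors. Gadgets that propagate a contraction
along a wire appear, for the exact threshold $4$, in~\cite{BBD}. Bonnet and
D\'epr\'es~\cite{BD} used vertices realising all neighbourhoods on a small
set to force exponential twin-width. Our scheduling problem is related to
vector scheduling~\cite{CK}, and the way we create its gap is in the spirit
of the combinatorial gap theorem of Barto and Kozik~\cite{BK}. Routing long
paths by a bounded number of monotone matchings is familiar from queue
layouts of subdivisions~\cite{DW}. Our algorithm follows the greedy scheme
of~\cite{tww4}. The improvement comes from a polynomial-time merging test and
from a different analysis, which uses the bound on neighbourhood complexity
of Bonnet, Foucaud, Lehtil\"a and Parreau~\cite{BFLP}.

\paragraph*{Organisation of the paper.}
Section~\ref{sec:prelims} contains the definitions. The algorithm for ordered
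graphs is presented in Section~\ref{sec:alg}, and the lower bound is proved
in Section~\ref{sec:hard}.

\section{Preliminaries}\label{sec:prelims}

\paragraph*{Graphs and orders.}
We write $[n]$ for $\{1,\ldots,n\}$. Graphs are finite, simple and nonempty.
An \emph{ordered graph} $(G,<)$ is a graph with a linear order on its
vertices. A \emph{division} is a partition of the vertex set into intervals.
A vertex set is \emph{complete} to a disjoint vertex set if all edges between
them are present, and \emph{anticomplete} to it if none is.

\paragraph*{Twin-width.}
Two disjoint sets $P,Q\subseteq V(G)$ are \emph{homogeneous} in $G$ if $P$ is
complete or anticomplete to $Q$. They are homogeneous in $(G,<)$ if, in
addition, one of them entirely precedes the other. Two parts of a partition
of $V(G)$ are \emph{red neighbours} if they are not homogeneous, and the
\emph{width} of the partition is the largest number of red neighbours of a
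part. A \emph{contraction sequence} is a sequence of partitions that starts
with the partition into singletons, ends with $\{V(G)\}$, and merges two
parts in each step. Its width is the largest width of its partitions. The
least width of a contraction sequence is the \emph{twin-width}, denoted
$\tww(G)$ or $\tww(G,<)$ according to the notion of homogeneity used.

We have $\tww(G)\le\tww(G,<)$. A sequence of divisions has the same width in
$G$ and in $(G,<)$.

\paragraph*{Traces.}
The \emph{trace} of a vertex $u$ on a set $Z$ is $N(u)\cap Z$. By $\tr(I,Z)$
we denote the number of distinct traces of vertices of $I$ on $Z$. This
number is monotone in both arguments. If $\tr(I,Z)=p\ge1$, then in polynomial
time we can find a set $A\subseteq Z$ with $|A|\le p-1$ and $\tr(I,A)=p$:
start with the empty set and keep adding a vertex that increases the number
of traces. We say that $A$ \emph{separates} these traces.

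\begin{theorem}[Bonnet et al.~\cite{BFLP}]\label{thm:traces}
If $\tww(G)\le d$, then every nonempty $A\subseteq V(G)$ satisfies
$\tr(V(G),A)\le (d+2)2^{d+1}|A|$.
\end{theorem}

\section{Contraction Sequences for Ordered Graphs}\label{sec:alg}

The goal of this section is the following upper bound.

\begin{theorem}\label{thm:alg}
There is a polynomial-time algorithm that, given an ordered graph $(G,<)$,
computes a contraction sequence of $(G,<)$ of width $\Oh((d+1)^8\,2^d)$,
where $d=\tww(G,<)$.
\end{theorem}

Write $V=V(G)$. We first compute a sequence of divisions and then split their
intervals according to traces. For an integer $k\ge0$ let
\[
  a=3k^2+6\qquad\text{and}\qquad r=2+a(k+1).
\]
The next lemma is a variant of the argument on rich divisions in~\cite{tww4}.

\begin{lemma}\label{lem:pair}
Suppose that $\tww(G,<)\le k$, and let $\Dd$ be a division with at least two
intervals. Then there are consecutive intervals $I,I'\in\Dd$ and a set
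$\Ee\subseteq\Dd$ with $|\Ee|\le a$ such that
$\tr(I\cup I',V\setminus\bigcup\Ee)\le k+1$.
\end{lemma}

\begin{proof}
The \emph{span} of a set is the smallest interval containing it. In a
contraction sequence of width at most $k$, take the first partition with a
part $P$ whose span contains two consecutive intervals $I,I'$ of $\Dd$. The
part $P$ has just been created. A set that meets four intervals of $\Dd$ has
two consecutive ones in its span. Hence every other part meets at most three
intervals, and $P$ meets at most six.

Any other part that meets $I\cup I'$ has a vertex strictly between two
vertices of $P$, so it is a red neighbour of $P$. In particular, at most
$k+1$ parts meet $I\cup I'$. At most $k^2$ parts other than $P$ can be
reached from $P$ by passing to a red neighbour once or twice. Let $\Ee$
consist of the intervals that meet $P$ or one of these parts. Then
$|\Ee|\le 3k^2+6$, and each part that meets $I\cup I'$ has a single trace on
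$V\setminus\bigcup\Ee$.
\end{proof}

Call an interval $I$ of a division $\Dd$ \emph{simple} if there is a set
$\Ff\subseteq\Dd$ with $I\in\Ff$, $|\Ff|\le r$ and
$\tr(I,V\setminus\bigcup\Ff)\le k+1$.

\begin{lemma}\label{lem:divisions}
Given $(G,<)$ and $k\le|V|$, in polynomial time we can either conclude that
$\tww(G,<)>k$ or compute a contraction sequence consisting of divisions in
which all intervals are simple.
\end{lemma}

\begin{proof}
Singletons are simple, and a simple interval remains simple when two other
intervals are merged. So in each step it suffices to find two consecutive
intervals whose union will be simple.

For each consecutive pair $I,I'$ we try the following, starting with
$\Ff=\{I,I'\}$. If $I\cup I'$ has at most $k+1$ traces on
$V\setminus\bigcup\Ff$, we accept the pair. Otherwise we choose $k+2$
vertices of $I\cup I'$ with distinct traces on this set, choose at most $k+1$
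vertices of the set that separate these traces, and add their intervals to
$\Ff$. We give up if the pair is still not accepted after $a$ such rounds.
For an accepted pair we have $|\Ff|\le r$, so it can be merged.

If $\tww(G,<)\le k$, consider $I,I'$ and $\Ee$ from Lemma~\ref{lem:pair}. In
every round, at least one of the separating vertices lies in $\bigcup\Ee$.
Thus every round adds a new member of $\Ee$ to $\Ff$, and this pair is
accepted.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Apply Lemma~\ref{lem:divisions} for $k=0,1,2,\ldots$ until it returns a
sequence. Then $k\le d$. Let $\Dd$ be a division in this sequence. Call
distinct intervals $I,J\in\Dd$ \emph{linked} if both $\tr(I,J)>k+1$ and
$\tr(J,I)>k+1$. Let $Z_I$ be the union of the intervals $J\neq I$ that are
not linked to $I$. We obtain a partition $\Pp(\Dd)$ by splitting every
interval $I$ according to the traces on $Z_I$.

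We first bound the number of parts inside $I$. Let $\Ff$ witness that $I$ is
simple. All intervals linked to $I$ belong to $\Ff$. We construct a set $A$
such that the trace of a vertex of $I$ on $A$ determines its trace on $Z_I$.
Start with at most $k$ vertices that separate the traces of $I$ on
$V\setminus\bigcup\Ff$. Then consider each $J\in\Ff\setminus\{I\}$ that is
not linked to $I$. If $\tr(I,J)\le k+1$, add at most $k$ vertices that
separate these traces. Otherwise $\tr(J,I)\le k+1$, and we add one vertex of
$J$ for each trace on $I$. In total $|A|\le r(k+1)$. By
Theorem~\ref{thm:traces}, the interval $I$ is split into at most
\[
  b=(d+2)2^{d+1}\,r(k+1)
\]
parts.

Parts of $\Pp(\Dd)$ that lie in distinct unlinked intervals $I,J$ are
homogeneous. Indeed, the first has a single trace on $J$, the second has a
single trace on $I$, and one precedes the other.

Now let $\Dd'$ be the division following $\Dd$. If $I\in\Dd$ is contained in
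$I'\in\Dd'$, then $Z_{I'}\subseteq Z_I$ by monotonicity of $\tr$. Hence
$\Pp(\Dd)$ refines $\Pp(\Dd')$, and we pass from the former to the latter by
merging parts in any order. Consider an intermediate partition and a part of
it contained in $I'\in\Dd'$. Its red neighbours lie in $I'$ or in intervals
of $\Dd'$ linked to $I'$. These are at most $r$ intervals of $\Dd'$, which
consist of at most $r+1$ intervals of $\Dd$. So the width is at most
$(r+1)b=\Oh((d+1)^82^d)$.

The first division yields the partition into singletons, and the last one
yields $\{V\}$. We have therefore computed a contraction sequence.
\end{proof}

\section{Hardness of Approximation}\label{sec:hard}

We now turn to the main result.

\begin{theorem}\label{thm:hard}
For every fixed integer $d\ge1296$ it is NP-hard to distinguish, given an
ordered bipartite graph $(G,<)$, between the cases
\[
  \tww(G,<)\le d\qquad\text{and}\qquad \tww(G)\ge 2^{d-14\sqrt d}.
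\]
\end{theorem}

As $\tww(G)\le\tww(G,<)$, the same gap holds for each of the two parameters
separately.

Throughout this section we fix an integer $q\ge2$ and put
\[
  t=q^2\qquad\text{and}\qquad h=2t.
\]
Let $H$ be an instance of $3$-colourability. We construct an ordered graph
$(G,<)$ such that $\tww(G,<)\le t+10q+96$ if $H$ is $3$-colourable, and
$\tww(G)\ge2^t-2$ otherwise.

\subsection{Constructing the tests}\label{sec:tests}

A \emph{query} is a pair $(v,\prec)$, where $v\in V(H)$ and $\prec$ is a
linear order on the set $[3]$ of colours. An \emph{answer} is a triple
$(v,\prec,a)$ consisting of a query and a colour. A \emph{query tree} is a
complete ternary rooted tree in which every inner node carries a query and
the three edges below it carry the three colours. Its leaves are called
\emph{positions}. They are ordered from left to right, where the children of
each node are arranged by the order $\prec$ in its query. The
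\emph{transcript} of a position is the sequence of answers along the path
from the root to it.

Let $\gamma\colon V(H)\to[3]$ be any map. The \emph{status} of an answer
$(v,\prec,a)$ under $\gamma$ is $\sco$ (correct) if $a=\gamma(v)$, it is
$\se$ (early) if $a\prec\gamma(v)$, and it is $\sla$ (late) otherwise. The
status of a position is that of the first incorrect answer in its transcript,
or $\sco$ if there is none. Thus every query tree has exactly one correct
position. The positions before it are early and those after it are late.

An \emph{item} is a triple $(i,T,p)$, where $i$ is an integer called the
\emph{index}, $T$ is a query tree and $p$ is a position of $T$. Let $S$ be a
sequence of items. Its \emph{pattern} under $\gamma$ is the word formed by
the statuses of its positions. We call $\gamma$ \emph{admissible} for $S$ if
it properly colours the subgraph of $H$ induced by the vertices that occur in
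the transcripts of these positions. For $\kappa=(x,y)\in\{\se,\sla\}^2$, the
sequence $S$ is \emph{$\kappa$-sorted} if its indices strictly increase and
its pattern under every admissible $\gamma$ belongs to
\[
  x^*\,\bigl(\sco\,\cup\,\se^*\sla^*\,\cup\,\sla^*\se^*\bigr)\,y^*.
\]
Such a pattern contains at most one $\sco$ and at most two maximal runs of
$\se$.

\begin{lemma}\label{lem:gap}
Suppose that $H$ is not $3$-colourable. Let $h_\kappa$, for
$\kappa\in\{\se,\sla\}^2$, be nonnegative integers with sum $m$, and let $I$
be a set of $6^m$ integers. Suppose that a position $\pi(i,T)$ of $T$ is
chosen for every $i\in I$ and every query tree $T$ of height $m$. Then for
some $\kappa$ there is a $\kappa$-sorted sequence of $2^{h_\kappa}$ items of
the form $(i,T,\pi(i,T))$.
\end{lemma}

\begin{proof}
We use induction on $m$. If some $h_\kappa$ is zero, any single item will do.
So assume that all of them are positive.

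For every $i\in I$ and every query $z$ there is a colour $c_i(z)$ with the
following property: for each query tree $T'$ of height $m-1$ there is a query
tree $T$ of height $m$ with root query $z$ and with subtree $T'$ below the
colour $c_i(z)$, such that $\pi(i,T)$ lies in this subtree. Otherwise we
could choose a counterexample $T'$ for each of the three colours and attach
them to a root with query $z$. The position chosen for the resulting tree
would lie in none of its three subtrees.

Split $I$ into its lower half $I_0$ and its upper half $I_1$. For
$b\in\{0,1\}$ let $c^b(z)$ be a most frequent value of $c_i(z)$ over
$i\in I_b$. We claim that there are queries $z_0,z_1$ for which the answers
$A_0=(z_0,c^0(z_0))$ and $A_1=(z_1,c^1(z_1))$ satisfy one of the following.
\begin{enumerate}
\item They have the same vertex and different colours.
\item They have adjacent vertices and the same colour, and this colour is
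  least in both orders.
\end{enumerate}
Indeed, if the first case never occurs, then $c^0(v,\prec)=c^1(v,\prec')$ for
all $v$, $\prec$ and $\prec'$. This common value defines a colouring of $H$.
It has a monochromatic edge, which gives the second case.

In both cases there is a pair $\kappa=(x,y)\in\{\se,\sla\}^2$ such that,
whenever $\gamma$ is proper on the vertices of $A_0$ and $A_1$,
\begin{equation}\label{eq:clash}
  A_1\text{ is correct}\ \Rightarrow\ A_0\text{ has status }x,
  \qquad
  A_0\text{ is correct}\ \Rightarrow\ A_1\text{ has status }y.
\end{equation}
In the first case this holds because a correct answer determines the colour
of the common vertex. In the second case it holds with $\kappa=(\se,\se)$.

For $b\in\{0,1\}$ choose $6^{m-1}$ indices $i\in I_b$ with
$c_i(z_b)=c^b(z_b)$. For each such $i$ and each $T'$ of height $m-1$, fix a
tree $T$ as in the definition of $c_i(z_b)$, and regard $\pi(i,T)$ as a
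position of $T'$. Apply the induction hypothesis to these positions, with
$h_\kappa$ decreased by one. We obtain a $\kappa_b$-sorted sequence $S'_b$
for some $\kappa_b$. Replacing each tree $T'$ by the corresponding $T$ gives
a sequence $S_b$ of items of the required form. The transcripts in $S_b$ are
those in $S_b'$ preceded by $A_b$. So the pattern of $S_b$ equals that of
$S'_b$ if $A_b$ is correct, and is a power of $\se$ or of $\sla$ otherwise.
Hence $S_b$ is $\kappa_b$-sorted as well.

If $\kappa_b\ne\kappa$ for some $b$, then $S_b$ has length $2^{h_{\kappa_b}}$
and we are done. Otherwise the concatenation $S_0S_1$ has length
$2^{h_\kappa}$ and increasing indices. Let $\gamma$ be admissible for it. If
$A_0$ is correct, then by~\eqref{eq:clash} its pattern is that of $S_0$
followed by a power of $y$. If $A_1$ is correct, it is a power of $x$
followed by the pattern of $S_1$. If neither is correct, it belongs to
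$\se^*\sla^*\cup\sla^*\se^*$. Thus $S_0S_1$ is $\kappa$-sorted.
\end{proof}

We use the lemma with all $h_\kappa$ equal to $h$. From now on, query trees
have height $4h$ and indices belong to $[6^{4h}]$. A \emph{chain} is a pair
$(i,T)$ of an index and a query tree. We number the chains $1,\ldots,N$ in
order of nondecreasing index, and the positions of each chain $1,\ldots,L$
from left to right, where $L=3^{4h}$.

A \emph{test} is a sequence of $2^h$ items that is $\kappa$-sorted for some
$\kappa$. A \emph{job} is a test together with one of its items $(i,T,p)$. We
say that the job is \emph{at position $p$} of the chain $(i,T)$. As $h$ is a
constant, all tests can be listed in polynomial time. We list the jobs test
by test, in the order of the items, and let $M$ be their number. We may
assume that $M\ge1$. Otherwise $H$ is $3$-colourable by Lemma~\ref{lem:gap},
and the reduction outputs a single vertex.

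\subsection{Constructing the ordered graph}

We first define a digraph $D$ of precedence constraints, whose vertices we
call \emph{nodes}. Then we replace its arcs by gadgets.

\paragraph*{Chains.}
Every job has two nodes called its \emph{start event} and its \emph{end
event}. Every chain $j\in[N]$ has two nodes $\alpha_j$ and $\omega_j$, called
\emph{markers}. We represent the chain $j$ by a directed path through its
markers and the events of its jobs, in the following order:
\begin{itemize}
\item the start events at position $1$, and then $\alpha_j$;
\item for $p=2,\ldots,L$, the start events at position $p$, and then the end
  events at position $p-1$;
\item the marker $\omega_j$, and then the end events at position $L$.
\end{itemize}
Events of the same kind at the same position are ordered arbitrarily. We also
add the directed path
$\alpha_1\to\cdots\to\alpha_N\to\omega_1\to\cdots\to\omega_N$.

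\paragraph*{Hubs and wires.}
Every test has a node called its \emph{hub}. Let
$\ell=h+\lceil\log_2(2M)\rceil$. Every job $J$ has two directed paths, called
\emph{wires}, and each wire has one node in each of the \emph{columns}
$0,\ldots,\ell$. The nodes in the columns $0,\ldots,\ell-1$ are new and
belong to only one wire.
\begin{itemize}
\item The \emph{start wire} leads from the hub of the test of $J$ through the
  columns $0,1,\ldots,\ell$. Its node in column $\ell$ is the start event of
  $J$. We denote its first arc by $e_J$.
\item The \emph{end wire} leads through the columns $\ell,\ell-1,\ldots,0$.
  Its node in column $\ell$ is the end event of $J$. We denote its last arc
  by $f_J$.
\end{itemize}
This completes $D$. Every node other than a hub has in-degree and out-degree
at most two. The \emph{sources}, that is, the nodes of in-degree zero, are
the hubs and possibly $\alpha_1$.

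\paragraph*{The graph.}
A \emph{block} is a set of $2^t$ vertices identified with $\{0,1\}^t$. For
every arc $e$ of $D$ we create \emph{head blocks} $B_{e,i}$ for $i\in[t]$,
and \emph{relay blocks} $R_{e,g,i}$ for $g\in[q]$ and $i\in[t]$. The union of
$R_{e,g,1},\ldots,R_{e,g,t}$ is the $g$-th \emph{relay} of $e$. It
\emph{serves} the $q$ head blocks $B_{e,i}$ with $\lceil i/q\rceil=g$.

Every node $u$ has $t$ \emph{classes} $C_{u,1},\ldots,C_{u,t}$. If $u$ is a
source, each class consists of one new vertex. Otherwise $C_{u,i}$ is the
union of the one or two blocks $B_{e,i}$, where $e$ enters $u$. The edges of
$G$ are the following.
\begin{itemize}
\item Let $x$ be a vertex in a relay block of an arc leaving $u$. Then $x$ is
  complete to $C_{u,i}$ for every $i$ with $x_i=1$.
\item Let $x$ be a vertex in a head block served by the $g$-th relay of $e$.
  Then $x$ is complete to $R_{e,g,i}$ for every $i$ with $x_i=1$.
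\item For every job $J$, the block $Y_J=B_{f_J,1}$ is complete to all relays
  of $e_J$.
\end{itemize}
Every edge joins a relay to a class, so $G$ is bipartite.

\paragraph*{The order.}
The \emph{bag} of a node consists of its classes and of the relays of the
arcs entering it. The bags partition $V(G)$. We order each bag so that every
block, every class, every relay and the union of all classes are intervals.

The bags are arranged according to the following order on the nodes. First
come the hubs, in the order of the tests, and then the columns
$0,\ldots,\ell$. In each of the columns $0,\ldots,h$ the wires appear in the
order of their jobs, with the start wire of a job directly before its end
wire. Column $\ell$ also contains the markers. It lists the paths of the
chains $1,\ldots,N$ one after another.

To order the remaining columns, number the wires $0,\ldots,2M-1$ as they
appear in column $\ell$. For $s\ge1$, column $h+s$ is obtained from column
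$h+s-1$ by stably sorting the wires on the $s$-th least significant bit of
their numbers. This is radix sort, so it arrives at the prescribed order in
column $\ell$.

For fixed $q$, the ordered graph $(G,<)$ can be computed from $H$ in
polynomial time.

\subsection{Bounding the twin-width from below}

\begin{lemma}\label{lem:sound}
If $H$ is not $3$-colourable, then $\tww(G)\ge2^t-2$.
\end{lemma}

\begin{proof}
Suppose that $\Pp_0,\Pp_1,\ldots$ is a contraction sequence of $G$ of width
$w\le2^t-3$. A block is \emph{touched} at time $s$ if two of its vertices lie
in the same part of $\Pp_s$. A node has \emph{fired} at time $s$ if it is a
source, or if all blocks in one of its classes are touched. Both properties
persist as $s$ grows.

\begin{claim}\label{cl:touch}
Let $x,x'$ lie in the same part of $\Pp_s$, and let $B$ be a block that is
complete to $x$ and anticomplete to $x'$. Then $B$ is touched at time $s-1$.
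\end{claim}

\begin{proof}
Every part that meets $B$ either contains $x$ and $x'$ or is a red neighbour
of their part. So $B$ meets at most $w+1$ parts of $\Pp_s$, and at most
$w+2<2^t$ parts of $\Pp_{s-1}$.
\end{proof}

\begin{claim}\label{cl:fire}
If a head block of an arc $e=(u,v)$ is touched at time $s$, then at time
$s-1$ some relay block of $e$ is touched and $u$ has fired.
\end{claim}

\begin{proof}
Two vertices of a head block differ in some coordinate. Hence some relay
block of $e$ is complete to one and anticomplete to the other, and
Claim~\ref{cl:touch} applies to it. In the same way, for two vertices of this
relay block there is a class of $u$ that is complete to one and anticomplete
to the other. If $u$ is not a source, Claim~\ref{cl:touch} applies to each
block in this class.
\end{proof}

Consequently, if a node has fired at time $s\ge1$, then all its in-neighbours
have fired at time $s-1$. The marker $\omega_1$ has fired at the end of the
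sequence but not at its beginning. For the rest of the proof, fix the last
time at which it has not fired. At this time all markers $\alpha_j$ have
fired and no marker $\omega_j$ has. On each chain, the fired nodes form an
initial segment.

For each chain $j$, let $\pi(j)$ be the largest position $p$ such that all
start events at positions up to $p$ have fired. It exists because $\alpha_j$
has fired. No end event at position $\pi(j)$ has fired. Indeed, if
$\pi(j)<L$, these events come after an unfired start event at position
$\pi(j)+1$, and if $\pi(j)=L$, they come after $\omega_j$.

By Lemma~\ref{lem:gap} there is a test all of whose $2^h$ jobs are at the
positions chosen by $\pi$. Let $J$ be one of these jobs. Its start event has
fired and its end event has not. Applying Claim~\ref{cl:fire} along its two
wires, we see that some relay block of $e_J$ is touched and that $Y_J$ is not
touched. Choose a part $P_J$ that contains two vertices of one relay block of
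$e_J$.

The parts $P_J$ are pairwise distinct. Indeed, for $J'\ne J$ the block $Y_J$
is complete to the relays of $e_J$ and anticomplete to those of $e_{J'}$. So
$P_J=P_{J'}$ would make $Y_J$ touched, by Claim~\ref{cl:touch}.

Finally, one of the $t$ vertices of the hub is adjacent to exactly one of the
two chosen vertices of $P_J$. Thus $P_J$ is the part of that hub vertex or a
red neighbour of it. It follows that
\[
  2^{2t}=2^h\le t(w+1)<t\,2^t,
\]
which is a contradiction.
\end{proof}

\subsection{Constructing a contraction sequence}

\begin{lemma}\label{lem:complete}
If $H$ is $3$-colourable, then $\tww(G,<)\le t+10q+96$.
\end{lemma}

We prove the lemma in the remainder of this subsection. All our partitions
are divisions, so we can ignore the order when counting red neighbours. To
\emph{contract} an interval means to merge the parts it consists of, from
left to right.

\paragraph*{The operations.}
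Initially only the sources are \emph{open}. If $u$ is open, we can \emph{run}
an arc $e=(u,v)$. To do so we treat its relays one at a time. For each relay
we contract each of its $t$ blocks, then each of the $q$ head blocks it
serves, and finally the relay itself. Once all arcs entering $v$ have been
run, we contract each class of $v$ and declare $v$ open. To run a wire means
to run its arcs in order.

For a job $J$ and $0\le s\le h$, the \emph{cell} $(J,s)$ is the union of the
bags of the two wires of $J$ in column $s$. It is an interval. As soon as
both wires of $J$ have been run, we \emph{finish} $J$ in three steps.
\begin{enumerate}
\item For each node of these wires in the columns $0,\ldots,h$, contract the
  union of its classes.
\item Contract each cell $(J,s)$.
\item Merge these cells with neighbouring parts so as to restore the
  following invariant.
\end{enumerate}
For each test and each $s\in\{0,\ldots,h\}$, cut the jobs of the test into
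consecutive segments of length $2^{h-s}$. The invariant is that, for every
maximal run of finished jobs within a segment, their cells in column $s$
together form one part. We call this part a \emph{pool}. Step~3 requires at
most two merges in each column.

\paragraph*{The schedule.}
We \emph{advance} along a chain by opening its nodes in order. To open a
node, we run the arc from its predecessor on the chain, if there is one. For
a start event we also run its wire. For a marker we also run the arc from the
preceding marker, if there is one. After opening an end event, we run its
wire and finish its job.

Fix a proper $3$-colouring $\gamma$ of $H$, and let $\pi(j)$ be the correct
position of the chain $j$ under $\gamma$. In the \emph{first pass} we treat
the chains $j=1,\ldots,N$ in turn. We advance until $\alpha_j$, the start
events at positions up to $\pi(j)$ and the end events at positions before
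$\pi(j)$ are open, and no further. The early jobs of the chain are then
finished, its correct jobs are started but not finished, and its late jobs
are not started. In the \emph{second pass} we treat the chains in the same
order and advance along each of them to its end. The markers are opened in
the order $\alpha_1,\ldots,\alpha_N,\omega_1,\ldots,\omega_N$, so every arc
is run at a time when its tail is open.

\begin{claim}\label{cl:runs}
At every moment, each test has at most two jobs that are started but not
finished, and at most three maximal runs of finished jobs.
\end{claim}

\begin{proof}
The indices in a test strictly increase. So the jobs on chains already
treated in the current pass form a prefix of the test. This prefix is
followed by at most one job on the current chain. In the first pass, the
states of the jobs in the prefix are given by the pattern under $\gamma$, and
the jobs on later chains are not started. In the second pass, the jobs in the
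prefix are finished, and the states of the jobs on later chains are given by
the pattern. The claim follows because the pattern has at most one $\sco$ and
at most two maximal runs of $\se$.
\end{proof}

\paragraph*{The width during the two passes.}
A vertex of a block is \emph{idle} until the contraction of its block reaches
it. In particular, an idle vertex forms a part by itself. The vertices of
sources are never idle.

\begin{claim}\label{cl:idle}
An idle vertex has no red neighbours.
\end{claim}

\begin{proof}
Let $x$ be idle in a relay block of $e=(u,v)$. It is complete or anticomplete
to each class of $u$, and these classes are not merged with anything else
before $e$ has been run. Its other neighbours lie in the head blocks served
by its relay, and in $Y_J$ if $e=e_J$. All of these are still idle.

Now let $x$ be idle in a head block of $e=(u,v)$. It is complete or
anticomplete to each block of the relay serving it, and these blocks have not
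yet been merged with anything else. Its neighbours in relays of arcs leaving
$v$ are idle, since $v$ is not open. If $x\in Y_J$, then $x$ is also complete
to the relays of $e_J$. These are not merged with anything else before we
finish $J$.
\end{proof}

Define the \emph{load} of a part $P$ as the number of other parts that
contain a neighbour of a vertex of $P$, not counting idle vertices. By
Claim~\ref{cl:idle}, it suffices to bound the loads of the parts that are not
idle vertices. At any moment at most one relay is under treatment, and it
consists of idle vertices and at most $t$ further parts. Every other relay is
entirely idle or contained in one part. We distinguish five kinds of parts.

\begin{enumerate}
\item \emph{A part contained in a relay of an arc $(u,v)$.} Its neighbours
  lie in the $t$ classes of the open node $u$, in $q$ head blocks, and
  possibly in a block $Y_J$. Its load is at most $t+q+1$.

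\item \emph{A part contained in the union of the classes of a node $u$ that
  is not a hub.} Its neighbours lie in the relays of at most four arcs
  incident with $u$, and possibly in those of an arc $e_J$. Its load is at
  most $t+5q$.

\item \emph{A part of a cell $(J,s)$ during Step~2.} After Step~1, each cell
  of $J$ consists of at most $2(q+1)$ parts. Neighbours lie in at most three
  cells of $J$, with two exceptions. For $s=0$ there are the $t$ vertices of
  the hub in place of a preceding cell. For $s=h$ there are $q$ relays and
  $t$ classes in column $h+1$ in place of a following cell. The load is at
  most $t+6(q+1)$.

\item \emph{A pool, or a part that arises in Step~3.} There are no edges
  between cells of different jobs. By the invariant, a pool in column $s$
  therefore has neighbours in at most one pool in column $s-1$ if $s>0$, and
  in at most two pools in column $s+1$ if $s<h$. During Step~3 each column
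  has at most two more parts than it has afterwards. A pool in column $0$
  also has the $t$ vertices of its hub as neighbours. A pool in column $h$ is
  a single cell, so it has neighbours in at most $t+q$ parts in column $h+1$.
  The load is at most $t+q+7$.

\item \emph{A vertex of a hub.} Its neighbours lie in the relays of the arcs
  $e_J$, where $J$ belongs to its test. By Claim~\ref{cl:runs} its load is at
  most $t+2q+3$. The three terms account for the relay under treatment, the
  relays of two unfinished jobs, and the pools in column $0$.
\end{enumerate}

\paragraph*{Completing the sequence.}
After the second pass all arcs have been run and all jobs are finished. For
each node outside the columns $0,\ldots,h$ we now contract the union of its
classes. This creates loads of at most $5q$; note that a hub now has
neighbours in only one pool. The bag of each such node then has at most
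$2q+1$ parts. Contracting these bags creates loads of at most $5(2q+1)$. We
arrive at a division whose parts are unions of bags and have load at most
$4$.

It remains to merge these parts. We do so greedily, as in~\cite{GM}. Call a
set of pairs of nodes \emph{monotone} if it can be listed so that both
coordinates are nondecreasing. Consider the pairs $(u,v)$ such that $u$
precedes $v$ and there is an edge between their bags. They are covered by
eight monotone sets:
\begin{itemize}
\item one for the arcs leaving hubs;
\item one for the pairs of nodes in column $0$ that belong to the same job;
\item two for the arcs between consecutive columns, according to the value of
  the bit used for sorting, which we take to be $0$ up to column $h$;
\item one for the arcs of the chains;
\item one for the arcs $\alpha_j\to\alpha_{j+1}$, one for the arcs
  $\omega_j\to\omega_{j+1}$, and one for $\alpha_N\to\omega_1$.
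\end{itemize}
Consider any division into $m\ge2$ unions of bags. A monotone set gives rise
to fewer than $2m$ pairs of intervals, so the sum of all loads is less than
$32m$. There are $\lfloor m/2\rfloor\ge m/3$ disjoint pairs of consecutive
intervals. For one of them the two loads sum to at most $96$. We merge this
pair, which does not increase the load of any other part. Repeating this
step, we reach $\{V(G)\}$ with all loads at most $96$.

Each bound obtained above is at most $t+10q+96$. This proves
Lemma~\ref{lem:complete}.\qed

\subsection{Proof of Theorem~\ref{thm:hard}}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply the construction with $q=\lfloor\sqrt d\rfloor-6$. If $H$ is
$3$-colourable, then Lemma~\ref{lem:complete} and $\sqrt d\ge36$ give
\[
  \tww(G,<)\le q^2+10q+96=(q+5)^2+71\le(\sqrt d-1)^2+71\le d.
\]
Otherwise Lemma~\ref{lem:sound} and $t\ge(\sqrt d-7)^2=d-14\sqrt d+49$ give
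\[
  \tww(G)\ge 2^t-2\ge2^{d-14\sqrt d}.
\]
For fixed $d$ the construction takes polynomial time, and $3$-colourability
is NP-hard.
\end{proof}

Combining the two theorems, we obtain the following.

\begin{corollary}
Assume that $\mathrm{P}\ne\mathrm{NP}$, and let $f$ and $g$ be any functions.
Suppose that an algorithm, given $d$ and an $n$-vertex graph of twin-width at
most $d$, computes a contraction sequence of width at most $g(d)$ in time
$n^{f(d)}$. Then $g(d)\ge2^{d-14\sqrt d}$ for all $d\ge1296$. The same holds
for ordered graphs, where $g(d)=2^{d+\Oh(\log d)}$ is achieved in polynomial
time.
\end{corollary}

\begin{proof}
Suppose that the inequality fails for some $d\ge1296$. Given an instance of
Theorem~\ref{thm:hard}, run the algorithm for $n^{f(d)}$ steps, and accept if
it returns a contraction sequence of width at most $g(d)$. This distinguishes
the two cases in polynomial time, whether the algorithm is applied to $G$ or
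to $(G,<)$. The last assertion is Theorem~\ref{thm:alg}.
\end{proof}

\end{document}
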